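# The threshold width of every transitive permutation group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedgut and Kalai asked how the sharpness of a threshold depends on the symmetry group of the event. We answer this up to a universal constant factor for every transitive permutation group $G$. The largest threshold width of a monotone $G$-invariant event is $\Theta(1/T(G))$, where $T(G)$ is given by an explicit formula in the orbit sizes of sets. The underlying influence inequality needs no monotonicity and holds uniformly over all i.i.d. measures on any fixed finite alphabet. It gives the optimal form, for each group, of the Kalai–Mossel threshold theorem for elections with several candidates.

## 1. Introduction

Let $G$ be a transitive permutation group on a set $\Omega$ of $n$ points. For a nonconstant increasing $G$-invariant function $g:\{0,1\}^\Omega\to\{0,1\}$, let $p_\alpha$ be the bias $p$ at which $\mathbb E_pg=\alpha$. Let $W(G)$ be the largest possible value of $p_{3/4}-p_{1/4}$. All logarithms are natural.

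### Previous results

- Friedgut and Kalai [5], using [2], proved $W(G)=O(1/\log n)$ and raised the problem of determining the dependence on $G$.
- Bourgain and Kalai [3] bounded influences in terms of the sizes $t$ for which every $t$-set has at least $\exp(t^{1+\varepsilon})$ images. This gave nearly sharp results for primitive groups. For properties of graphs on $m$ vertices it gave influence at least of order $(\log m)^{2-\varepsilon}$. Kelman, Kindler, Lifshitz, Minzer and Safra [9] improved the general bound, reaching $(\log m/\log\log m)^2$ for graphs.
- In 2026 OpenAI [14, 15] proved the sharp bounds conjectured in [5] for graphs and for hypergraphs of fixed uniformity.
- For alphabets of size $q$, Kalai and Mossel [6] showed that the threshold region has measure $O_q(\log\log n/\log n)$. Lepsveridze and Lin [11] improved this to $O_q(1/\log n)$. These two bounds use only transitivity.

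### New results

Let $U^G$ be the set of images of $U\subseteq\Omega$ under $G$. Define

$$
T(G)=\min_{\emptyset\ne U\subseteq\Omega}\ |U^G|^{1/|U|}\cdot\min\Big\{|U|,\ \sqrt{|U|\log(e|U^G|)}\Big\},
$$

and let $T_0(G)=\min_{U\neq\emptyset}|U|\,|U^G|^{1/|U|}\ge T(G)$.

Give $[q]^\Omega$ a product measure $\mu^{\otimes\Omega}$. For $f:[q]^\Omega\to\{0,1\}$, let $I_i(f)$ be the probability that $f$ is nonconstant in $x_i$ when the other coordinates are fixed at random. Put $I(f)=\sum_iI_i(f)$.

**Theorem 1.** Let $G$ be any transitive permutation group.

**(a)** For every probability measure $\mu$ on $[q]$ and every $G$-invariant $f:[q]^\Omega\to\{0,1\}$,

$$I(f)\ge c_q\,T(G)\operatorname{Var}(f),$$

where $c_q>0$ depends only on $q$. If $G$ contains no 3-cycle, the same holds with $T_0(G)$ in place of $T(G)$.

**(b)** There are an increasing $G$-invariant $g:\{0,1\}^\Omega\to\{0,1\}$ and an interval of biases in $(0,7/8]$, of length $1/(128\,T(G))$, on which $1/4\le\mathbb E_pg\le3/4$ and $I(g)\le32\,T(G)$.

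Following [6], call $F:[q]^\Omega\to[q]$ *monotone* if $F(x)=a$ remains true when coordinates are changed to $a$. Call it *fair* if it commutes with permutations of $[q]$. Let $\gamma$ be normalized Lebesgue measure on the simplex of measures on $[q]$.

**Corollary 2.**

1. $W(G)=\Theta(1/T(G))$, with universal constants.
2. If $F$ is monotone and $G$-invariant, $a\in[q]$ and $0<\varepsilon<1/2$, then
$$\gamma\{\mu:\varepsilon\le\mathbb P_\mu(F=a)\le1-\varepsilon\}\le \frac{C_q}{T(G)}\log\frac{1-\varepsilon}{\varepsilon}.$$
For $\varepsilon=1/4$ this is optimal for every $G$, up to a factor depending on $q$.
3. (Jury theorem.) If $F$ is also fair and $\mu(a)\ge\delta+\max_{b\ne a}\mu(b)$ with $\delta>0$, then $\mathbb P_\mu(F\ne a)\le q\,e^{-c'_q\delta\, T(G)}$.

**Examples.** By Theorem 1, $T\asymp T_0$ for groups without 3-cycles.

*Hypergraphs.* Let $\mathrm{Sym}(m)$ act on $r$-sets, with $r\ge2$ fixed. A set of $u\le\sqrt m/r$ edges has at least $\exp(\frac12u^{1/r}\log m)$ images, and cliques attain this exponent up to a constant factor. Hence $T\asymp_r(\log m)^{r/(r-1)}$. This recovers the bounds of [14, 15] and extends them to the edge-coloured properties of [6].

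*Bipartite graphs.* Let $\mathrm{Sym}(a)\times\mathrm{Sym}(b)$ act on $[a]\times[b]$, with $2\le a\le b$. Then

$$T\asymp a\,b^{1/a}\quad(a\le\log b),\qquad T\asymp u_0:=\log b\cdot\log\frac{ea}{\log b}\quad(a\ge\log b).$$

The upper bounds come from a full column and from a $\lceil\log b\rceil\times\lceil\log(ea/\log b)\rceil$ rectangle. Conversely, a $u$-set meeting $s$ rows and $t$ columns has $u\le st$ and at least $(a/s)^s(b/t)^t$ images. Thus $u|U^G|^{1/u}\ge hb^{1/h}$ with $h=u/t\le a$, which suffices when $a=O(\log b)$. Otherwise $\log|U^G|\ge c\sqrt{uu_0}$ whenever $u\le u_0$, which also suffices.

### Method and credit

Suppose that $D\approx I(f)/\operatorname{Var}(f)$ is much smaller than $T_0(G)$. We first show that a typical set in the Fourier spectrum lies in short orbits of a subgroup of index $e^{O(D)}$ (§4). This conclusion tolerates the logarithmic losses of [3, 9]. Group theory then partitions $\Omega$ into rows permuted by large alternating groups (§5). These symmetries survive suitable restrictions, which gives the sharp bound (§§6–7).

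The induction by restrictions in §3 follows the ideas of [3, 9]. Lemma 3 is a variant of the hypercontractive inequality of [8]. Restricting to a random block of vertices, as in §§6–7, is the idea of [14, 15]. The influence estimate in §2 adapts Kane's argument [7]. The results cited in §5 rely on the classification of finite simple groups.

## 2. The extremal functions, and the corollary

**Proof of Theorem 1(b).** Let $U$ attain $T=T(G)$. Put $u=|U|$, let $U_1,\dots,U_L$ be the images of $U$, and put $y=\min\{u,\sqrt{u\log(eL)}\}$. Let $g_s$ indicate that some $U_j$ contains at least $s$ ones. Let $h_j$ indicate that one of $U_1,\dots,U_j$ does, with $h_0=0$.

For $i\notin U_j$ we have $I_i(h_j)\le I_i(h_{j-1})$. For increasing $h$ we have $p(1-p)I_i(h)=\mathbb E[h\cdot(x_i-p)]$. Telescoping and the subgaussian maximal inequality give

$$
p(1-p)I(g_s)\le\sum_j\mathbb E\Big[(h_j-h_{j-1})\sum_{i\in U_j}(x_i-p)\Big]\le\mathbb E\max_j\Big(\sum_{i\in U_j}(x_i-p)\Big)_+\le y .
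$$

Take the largest $s\in[1,u]$ with $\mathbb E_{3/4}g_s\ge1/4$. We claim that some $p_0\in[L^{-1/u}/4,\,3/4]$ has $\mathbb E_{p_0}g_s\in[1/4,1/2]$. If $s=u$, this follows from $\mathbb E_pg_u\le Lp^u$. If $s<u$, turning each zero into a one with probability $1/2$ shows that $\frac12\mathbb E_{1/2}g_s\le\mathbb E_{3/4}g_{s+1}<1/4$, so some $p_0\in[1/2,3/4]$ works.

On $[p_0,7/8]$, Russo's formula now gives $\frac{d}{dp}\mathbb E_pg_s=I(g_s)\le32T$. The interval $[p_0,\,p_0+1/(128T)]$ is as required. ∎

**Proof of Corollary 2 from Theorem 1.** Let $f=\mathbf 1[F=a]$ and $\xi=\sum_{b\ne a}(\delta_a-\delta_b)$. If $f$ is nonconstant in $x_i$, it equals $1$ at $x_i=a$ and $0$ at some other letter. Hence $\partial_\xi\mathbb E_\mu f\ge I(f)$, and the log-odds of $\{F=a\}$ increase at rate at least $c_qT(G)$ in direction $\xi$. This gives the upper bound in (1) and, by Fubini, the one in (2).

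The lower bounds follow from part (b). For (2), let $F=1$ if $g((\mathbf 1[x_i=1])_i)=1$, and $F=2$ otherwise.

For (3), $a$ is still a most likely letter under $\mu'=\mu-(\delta/q)\xi$. Monotonicity and fairness give $\mathbb P_{\mu'}(F=a)\ge\mathbb P_{\mu'}(F=b)$ for all $b$, so $\mathbb P_{\mu'}(F=a)\ge1/q$. Integrate from $\mu'$ to $\mu$. ∎

The rest of the paper proves Theorem 1(a).

## 3. Setup and Fourier estimates

By continuity we may assume that $\mu$ has full support. We may also assume $0<\mathbb Ef\le1/2$. Put $V=\operatorname{Var}f$, so that $\mathbb Ef\le2V$.

**Constants.** The symbols $C$, $C_j$ and $O(\cdot)$ involve constants depending only on $q$. We take $K$ large compared with all of them, and then $D_0$ large compared with $K$. Set

$$D=\max\{10qI(f)/V,\ \log n,\ D_0\},\qquad Q_1=\exp(D^{0.01}),\qquad Q_2=\exp(D^{0.6}).$$

The theorem of [2] and transitivity give $I(f)\ge cV\log n$, and the Efron–Stein inequality gives $I(f)\ge V$. So $D$ is at most $I(f)/V$ times a constant depending only on $q$. If $T_0(G)\le KD$ we are done. Writing $\ell(U)=\log|U^G|$, we therefore **assume**

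$$
\ell(U)\ge|U|\log\frac{KD}{|U|}\qquad\text{for all nonempty }U\subseteq\Omega. \tag{H}
$$

We will deduce that $G$ contains a 3-cycle and that $T(G)=O(D)$. This proves both assertions of Theorem 1(a).

Call $U$ *cheap* if $D\le|U|\le2D$ and $\ell(U)=O(D)$. By (H), cheap sets do not exist.

Let $G_{(Z)}$ be the pointwise stabilizer of $Z$, and put $\eta(Z)=\log[G:G_{(Z)}]$. The function $\eta$ is monotone and subadditive, and

$$\eta(Z)\le\ell(U)+|Z|\log|U|\qquad(Z\subseteq U).\tag{1}$$

**The basis.** Order the letters so that $\mu(1)\le\dots\le\mu(q)$. For $c<q$, let $\chi_c$ have mean $0$ and variance $1$, vanish on letters below $c$, and be constant on letters above $c$. Together with $1$, these functions form an orthonormal basis. They satisfy $\|\chi_c\|_\infty\le\mu(c)^{-1/2}$ and $\|\chi_c\|_1\le2\mu(c)^{1/2}$.

A *pattern* $S$ is a set of coordinates with a colour $c(i)\in[q-1]$ at each $i\in S$. We use set notation for its underlying set, and $S\cap J$ keeps the colours. The functions $\chi_S=\prod_{i\in S}\chi_{c(i)}(x_i)$ form an orthonormal basis. Put

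$$r_i(S)=1/\mu(c(i))\ge2,\qquad\pi(S)=\sum_{i\in S}r_i(S),\qquad\Pi(S)=\prod_{i\in S}r_i(S).$$

Below, $g$ denotes a $\{0,1\}$-valued function of any set of coordinates. We have

$$\big|\mathbb E_{x_i}[g\,\chi_c(x_i)]\big|\le\mu(c)^{1/2}\,\mathbf 1[g\text{ is nonconstant in }x_i].\tag{2}$$

By Parseval,

$$\sum_S\pi(S)\hat g(S)^2\le qI(g).\tag{3}$$

Call $w(S)=\hat f(S)^2$ the *weight* of $S$. Call $S$ *tame* if it is nonempty and $\pi(S)\le D$. Tame patterns have size at most $D/2$, and by (3) their total weight is at least $0.9V$.

**Lemma 3.** If $v=\sum_{|S|\le k}v_S\chi_S$, then

$$\|v\|_4^4\le C^k\sum_{S,S'}v_S^2v_{S'}^2\prod_{i\in S\cap S'}r_i(S').$$

*Proof.* If $X$ has mean zero and $\epsilon$ is an independent random sign, expansion shows that $\mathbb E(a+X)^4\le\mathbb E(a+2\epsilon X)^4$ for real $a$. Apply this one coordinate at a time. We get $\|v\|_4\le\|\sum_U2^{|U|}\epsilon_Uv^{U}\|_4$, where $v^U$ collects the terms with underlying set $U$ and $\epsilon_U=\prod_{i\in U}\epsilon_i$.

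Bonami's inequality in the signs [13, Ch. 9], followed by Cauchy–Schwarz over the colourings of each $U$, gives $\|v\|_4^4\le C^k\,\mathbb E(\sum_Sv_S^2\chi_S^2)^2$. Finally, $\mathbb E\chi_S^2\chi_{S'}^2\le\prod_{i\in S\cap S'}r_i(S')$. ∎

In particular, $\|v\|_4^4\le C^kP\|v\|_2^4$ if all patterns of $v$ have $\Pi(S)\le P$. Apply the dual of this inequality to the functions in (2). For any family $\mathcal F$ of patterns that contain $i$, have size at most $k$, and satisfy $\Pi(S)\le P$, we obtain

$$\sum_{S\in\mathcal F}\hat g(S)^2\le C^kP^{1/2}I_i(g)^{3/2}.\tag{4}$$

**Restrictions.** Given a set $J$ of coordinates, let $g_z$ be $g$ with the coordinates outside $J$ fixed to a random $z$. Then $\mathbb E_zI_i(g_z)=I_i(g)$ for $i\in J$, and

$$\widehat{g_z}(Z)=\sum_{S\cap J=Z}\hat g(S)\chi_{S\setminus J}(z).$$

Let $\Phi_t(g,\delta)$ be the sum of $\hat g(Z)^2$ over the patterns with $|Z|\le t$, $\hat g(Z)^2\le\delta$ and all $r_i(Z)\le D$.

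**Lemma 4.** Let $\mathcal F$ be a family of patterns with $|S\cap J|\le t$ and all $r_i(S)\le D$. Put $v_Z=\sum_{S\in\mathcal F,\,S\cap J=Z}\hat g(S)\chi_{S\setminus J}$. Then

$$\sum_{S\in\mathcal F}\hat g(S)^2\le\mathbb E_z\Phi_t(g_z,\delta)+2(\mathbb Eg)^{3/4}\Big(\delta^{-1}\sum_Z\|v_Z\|_4^4\Big)^{1/4}.$$

*Proof.* Put $u_Z(z)=\widehat{g_z}(Z)$. The left side is $X=\sum_Z\mathbb E[v_Zu_Z]$. The part where $u_Z^2\le\delta$ is at most $\frac12X+\frac12\mathbb E_z\Phi_t(g_z,\delta)$. For the rest, use Hölder's inequality and $\sum_Z\mathbb E\big[|u_Z|^{4/3}\mathbf 1_{u_Z^2>\delta}\big]\le\delta^{-1/3}\mathbb Eg$. ∎

**Lemma 5.** For $1\le t\le D$ and $0<\varepsilon\le D^{-2}$,

$$\Phi_t(g,\varepsilon^{Ct\log D})\le\varepsilon\, e^{C\log^2D}(I(g)+\mathbb Eg).$$

*Proof.* For $t$ a power of two, put $a_t=t(2+6\log_2t)$, $b_1=q$ and $b_{2t}=(2t+1)(2b_t+5)$. It suffices to show that $\Phi_t(g,\varepsilon^{a_t})\le\varepsilon b_t(I(g)+\mathbb Eg)$. For $t=1$ this follows from (2), since each coefficient counted satisfies $\hat g(Z)^2\le\varepsilon|\hat g(Z)|$.

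Choose $J$ at random as follows: pick $p$ uniformly in $[0,1]$, then include each coordinate independently with probability $p$. For each $S$, the size $|S\cap J|$ is uniform on $\{0,\dots,|S|\}$. Hence some $J$ has the following property. Among the patterns counted by $\Phi_{2t}(g,\varepsilon^{a_{2t}})$, the family $\mathcal F$ of those with $|S\cap J|\le t$ and $|S\setminus J|\le t$ carries at least a $1/(2t+1)$ fraction of the sum.

Put $\theta=\varepsilon^{a_t+t+4}$. Group $\mathcal F$ into classes according to $S\cap J$, and consider the classes with $\sum\hat g(S)^2\le\theta$. For these, Lemma 3 gives

$$\sum_Z\|v_Z\|_4^4\le(CD)^t\theta\,\mathbb Eg\le\varepsilon^{a_t+4}\,\mathbb Eg.$$

By Lemma 4 and induction, they contribute at most $\varepsilon(b_t+2)(I(g)+\mathbb Eg)$. The same holds when we group according to $S\setminus J$. At most $(\mathbb Eg/\theta)^2$ patterns remain. They contribute at most $\varepsilon^{a_{2t}}\theta^{-2}\mathbb Eg\le\varepsilon\,\mathbb Eg$. ∎

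## 4. The spectrum lies in short orbits

Call a tame pattern $S$ *good* if there is a subgroup $H\le G$ with $\log[G:H]=O(\sqrt{|S|D})$ such that:

- every point of $S$ lies in an $H$-orbit of size at most $Q_2$;
- at least half of the points of $S$ lie in $H$-orbits with size in $[D,Q_1]$.

**Proposition 6.** Good patterns have total weight at least $0.8V$.

*Proof.* **Step 1: subsets of $S$ have large stabilizers.** Fix integers $1\le j\le t\le k\le D$. With $C_1$ a large constant, put

$$\Lambda=\log^7D,\qquad\kappa=4C_1k\,\frac{\log(KD/k)}{\log K}.$$

Thus $4C_1k\le\kappa\le4C_1k\log(eD/k)$. Call a $t$-set $Z$ *bad* if $\eta(Z)>\kappa+jt\Lambda$.

Fix $J$, and let $\mathcal F$ consist of the tame $S$ of size $k$ for which $S\cap J$ is a bad $t$-set. Define $v_Z$ as in Lemma 4, with $g=f$. Lemma 3 gives

$$
\sum_Z\|v_Z\|_4^4\le C^k\sum_{S\in\mathcal F}w(S)\sum_{S\cap J\subseteq U\subseteq S}\omega(U),\qquad
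\omega(U):=\sum_{\text{tame }S'\supseteq U}w(S')\prod_{i\in U}r_i(S').
$$

The function $\omega$ is $G$-invariant, and its sum over all $u$-sets is at most $D^u/u!$. So, with $u=|U|$ and $\psi(u)=u\log(eD/u)$,

$$\omega(U)\le e^{\psi(u)-\ell(U)}.$$

We claim that every $U$ in the sum above satisfies

$$\ell(U)-\psi(u)\ge X:=C_1k+jt\log^5D.$$

If $u\log(K/e)\ge X$, this follows from (H). Otherwise $u\le u_1+jt\log^5D$, where $u_1=C_1k/\log(K/e)\le D$. Considering $u\le u_1$ and $u>u_1$ separately, we get

$$\psi(u)\le\psi(u_1)+jt\log^5D\,\log(eD)\le\kappa/2+2jt\log^6D.$$

On the other hand, (1) gives $\ell(U)\ge\kappa+jt\Lambda-t\log D$. The claim follows.

For $C_1$ large we conclude that $\sum_Z\|v_Z\|_4^4\le V\exp(-jt\log^5D)$. Apply Lemmas 4 and 5 with $\varepsilon=\exp(-j\log^3D)$ and $\delta=\varepsilon^{Ct\log D}$. They show that $\mathcal F$ has weight at most $D^{-10j}V$.

Now choose $J$ at random as in Lemma 5. With probability $1/(k+1)$ the set $S\cap J$ has size $t$, and it is then a uniform $t$-subset of $S$. So the tame $S$ of size $k$ in which at least a $D^{-j}$ fraction of the $t$-subsets are bad have weight at most $D^{-7}V$. Discard these patterns for all $(j,t,k)$. This loses weight at most $V/10$.

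**Step 2: construction of $H$.** Let $S$ be a remaining tame pattern, of size $k$. Since $\binom kt\le D^t$, the case $j=t$ shows that $\eta(Z)\le\kappa+|Z|^2\Lambda$ for *every* $Z\subseteq S$.

Start with $Z=\emptyset$, and repeatedly add a point of $S$ whose $G_{(Z)}$-orbit is larger than $Q_2$. For $t=\lceil\sqrt{k/\Lambda}\rceil$ we have $t\log Q_2>\kappa+t^2\Lambda$, so the process stops after fewer than $t$ steps. The final set $Z_1$ has $\eta(Z_1)\le\kappa+k$, and all points of $S$ lie in $G_{(Z_1)}$-orbits of size at most $Q_2$.

Next take $j=1$, $t=\lceil k/\Lambda\rceil$ and $b=\kappa+t\Lambda$. Note that $b\le\frac t8\log Q_1$. We claim that some $Z_2\subseteq S$ with $|Z_2|<t$ and $\eta(Z_2)\le b$ leaves at most $k/4$ points of $S$ in $G_{(Z_2)}$-orbits larger than $Q_1$.

Suppose not, and sample $t$ points of $S$ without replacement. Call a step successful if $\eta$ already exceeds $b$, or if it increases by more than $\log Q_1$. Each step succeeds with conditional probability at least $1/4$. So with probability at least $1/7$ there are at least $t/8$ successes, and then the sampled set is bad. This contradicts Step 1.

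If $t=1$ then $Z_2=\emptyset$, and otherwise $t\Lambda\le2k$. Therefore $H=G_{(Z_1\cup Z_2)}$ satisfies

$$\log[G:H]\le2\kappa+3k\le3\kappa=O(\sqrt{kD}).$$

**Step 3: few points lie in very short orbits.** Suppose that the $H$-orbits of size less than $D$ cover at least $k/4$ points. Then some union $U$ of them has $k/4\le|U|\le2D$. By (H),

$$\tfrac k4\log(KD/k)\le\ell(U)\le\log[G:H]\le3\kappa,$$

which is false for $K$ large. So at least $k/2$ points of $S$ lie in orbits with size in $[D,Q_1]$. ∎

## 5. The structure of the group

We use four known facts.

**(G1)** (Maróti [12].) A primitive group of degree $m$ has order at most $m^{1+\log_2m}$, or is one of four Mathieu groups, or lies between $\mathrm{Alt}(a)^r$ and $\mathrm{Sym}(a)\wr\mathrm{Sym}(r)$ acting on $r$-tuples of $t$-subsets of $[a]$, where $1\le t\le a/2$ and $m=\binom at^r$.

**(G2)** ([4, Theorem 5.2A].) Let $M\ge10$ and $1\le r\le M/4$. A subgroup of $\mathrm{Alt}(M)$ of index less than $\binom Mr$ preserves a set of fewer than $r$ points and contains the alternating group on its complement.

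**(G3)** (Babai's Unaffected Stabilizer Theorem [1], transitive case.) If a transitive group of degree $d$ maps onto $\mathrm{Alt}(m)$, where $m>\max\{8,\,2+\log_2d\}$, then a point stabilizer does not map onto $\mathrm{Alt}(m)$.

**(G4)** There is an absolute $c>0$ with the following property. If a nonabelian finite simple group is not alternating and has a section $\mathrm{Alt}(m)$, then its proper subgroups have index at least $e^{cm}$.

Fact (G4) is a standard consequence of the classification. A simple group of Lie type and rank $r$ has minimal permutation degree at least exponential in $r$ [10, §5.2]. It is also a section of a finite group $GL_d$ with $d=O(r)$. For $p\in\{3,5\}$ different from the characteristic, $p$-subgroups of $GL_d$ are monomial over the algebraic closure, and so have $O(d)$ generators. Since $\mathrm{Alt}(m)$ contains $(\mathbb Z/p)^{\lfloor m/p\rfloor}$, we get $m=O(r)$.

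We also use that proper subgroups of $\mathrm{Alt}(m)$, for $m\ge5$, have index at least $m$.

### 5.1 Short orbits yield alternating actions

**Lemma 7.** Suppose that $[G:H]=e^{O(D)}$ and that $i$ lies in an $H$-orbit with size in $[D,Q_1]$. Then some $H_1\le H$ with $[G:H_1]=e^{O(D)}$ has an orbit containing $i$ that is partitioned into $m$ cells of size $s$, such that $H_1$ induces at least $\mathrm{Alt}(m)$ on the cells and

$$K^{1/3}D\le m\le Q_1,\qquad s\le\log Q_1.$$

*Proof.* Take a maximal chain of blocks of imprimitivity from $\{i\}$ to the $H$-orbit of $i$. Let $X$ be its first member of size at least $D$, and let $H_1$ be the stabilizer of $X$ in $H$. Then $[H:H_1]\le Q_1$. The images of the preceding block partition $X$ into $m\le Q_1$ cells of size $s<D$, on which $H_1$ induces a primitive group $P$.

Put $y=\lceil D/s\rceil\le m$. Any union $U$ of $y$ cells has size in $[D,2D]$. If $|P|\le e^D$, then $U$ is cheap. So $P$ is of the last type in (G1), with $a\le m$ and $tr\le\log_2m$.

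Suppose that $tr\ge2$. Fix $\min\{a,\,t+\lceil2\sqrt D\rceil\}$ letters in each of the $r$ copies of $[a]$. The resulting subgroup has index at most $e^D$ in $P$, and it fixes at least $\min\{m,2D\}\ge y$ cells. This again gives a cheap set. Hence $P\ge\mathrm{Alt}(m)$.

Finally, (H) gives $ys\log(K/2)\le\ell(U)\le O(D)+y\log(em/y)$. Thus $em/y\ge K^{s/2}$, which implies $m\ge K^{1/3}D$ and $s\le\log m$. ∎

### 5.2 Atoms and vertices

An *atom* of a finite group is a nontrivial perfect subnormal subgroup $A$ with a unique maximal normal subgroup $A^*$. The next lemma goes back to Wielandt [16].

**Lemma 8.** If $A$ is an atom, $X$ is subnormal and $A\not\le X$, then $[A,X]\le A^*$.

*Proof.* Induct on the order of the ambient group $L$, which we may take to be $\langle A,X\rangle$. If $A=L$, then $X\le A^*$. Otherwise the normal closures $\tilde A$ of $A$ and $\tilde X$ of $X$ are proper. Since $L=A\tilde X$, we have $A\not\le\tilde X$, and so $A\cap\tilde X\le A^*$.

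Suppose that $A^x\ne A$ for some $x\in\tilde X$. Induction in $\tilde A$ gives $[A,A^x]\le A^*$. Modulo $\tilde X$, the groups $A$ and $A^x$ have the same perfect image. So $A\tilde X=A^*\tilde X$, whence $A=A^*(A\cap\tilde X)=A^*$, a contradiction. Hence $\tilde X$ normalizes $A$, and $[A,X]\le A\cap\tilde X\le A^*$. ∎

Call an atom $A$ of $G$ *large* if $A/A^*\cong\mathrm{Alt}(M)$ with $M\ge K^{1/3}D$. Let $\Gamma_A$ be its natural set of $M$ *vertices*. Formally, a vertex is a pair consisting of $A$ and a subgroup of index $M$ in $A$ that contains $A^*$. Thus $G$ acts on the set of all vertices by conjugation. Lemma 8 gives:

$$\text{an atom }A'\ne A\text{ with }|A'|\le|A|\text{ normalizes }A\text{ and fixes }\Gamma_A\text{ pointwise.}\tag{5}$$

If $A$ has $t$ conjugates, (5) shows that they generate a group with quotient $\mathrm{Alt}(M)^t$. So $[G:N_G(A)]=t\le\log_2n!\le n^2$.

Let $B\subseteq\Gamma_A$ with $|B|\ge5$, and let $L_B$ be the subgroup of $A$ fixing $\Gamma_A\setminus B$ pointwise. The normal subgroups of $L_B$ that map onto $\mathrm{Alt}(B)$ are closed under intersection, because $[X,Y]\le X\cap Y$. Let $A_B$ be the smallest of them. This construction commutes with conjugation. If $B\subseteq B'$ then $A_B\le A_{B'}$, because $A_{B'}\cap L_B$ maps onto $\mathrm{Alt}(B)$.

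Let $[G:H]=e^{O(D)}$. By (G2), the image of $H\cap A$ in $\mathrm{Alt}(\Gamma_A)$ contains the alternating group on its largest orbit. The complement $\sigma_A(H)$ of that orbit satisfies

$$|\sigma_A(H)|\le\log_2[G:H]\le M/100.$$

Passing to a subgroup of $H$ can only enlarge $\sigma_A(H)$. The key property is

$$B\cap\sigma_A(H)=\emptyset\quad\Longrightarrow\quad A_B\le H.\tag{6}$$

To prove it, we may take $B=\Gamma_A\setminus\sigma_A(H)$. Then $H\cap L_B$ maps onto $\mathrm{Alt}(B)$ and has index $e^{O(D)}$ in $L_B$. By (G3), the kernel of the action of $L_B$ on its cosets cannot map trivially to $\mathrm{Alt}(B)$. So this kernel maps onto $\mathrm{Alt}(B)$ and contains $A_B$, which proves (6).

For a point $i$, write $\sigma_A(i)=\sigma_A(G_i)$; recall that $\log n\le D$. Let $a\in\sigma_A(i)$. Call $B\subseteq\Gamma_A$ *admissible for $(i,a)$* if $B\cap\sigma_A(i)=\{a\}$ and $5\le|B|\le M/2$. We note two properties.

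- By (6), admissible sets of equal size are conjugate under $G_i$. So the orbit size $|A_Bi|$ depends only on $|B|$.
- For $\tau\in A_B$ we have $\sigma_A(\tau i)\cap B=\{\tau a\}$. So $\tau i\mapsto\tau a$ is a well-defined equivariant map from $A_Bi$ onto $B$.

Say that $a$ is *light at $i$* if $M\le2Q_1$ and $|A_Bi|\le Q_2|B|$ for all admissible $B$. Say that it is *free at $i$* if moreover $|A_Bi|\le|B|\log Q_1$ for all such $B$.

### 5.3 Every point has exactly one free vertex

**Lemma 9.** Under the hypotheses of Lemma 7, there are a large atom $A$ and a vertex $a\in\Gamma_A\setminus\sigma_A(H)$ that is free at $i$.

*Proof.* Let $\varphi$ be the action of $H_1$ on the $m$ cells. Choose a subnormal subgroup $A$ of $G$ that is minimal subject to $\varphi(A\cap H_1)\ne1$. This image is subnormal in $\varphi(H_1)$, so it contains $\mathrm{Alt}(m)$.

Suppose that $A$ has two distinct maximal normal subgroups $X_1$ and $X_2$. Then $A=X_1X_2$, so $(X_1\cap H_1)(X_2\cap H_1)$ has index at most $[G:H_1]^2=e^{O(D)}$ in $A$. By minimality this product lies in $\ker\varphi$, so its index is at least $m!/2$, a contradiction. Hence $A$ has a unique maximal normal subgroup $A^*$.

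By minimality again, $\varphi|_{A\cap H_1}$ factors through the image $\bar H$ of $A\cap H_1$ in the simple group $A/A^*$. This image has index $e^{O(D)}$, while $m\ge K^{1/3}D$. It follows that $A/A^*\cong\mathrm{Alt}(M)$ with $M\ge m$: directly if $\bar H=A/A^*$, and by (G4) otherwise. In particular $A$ is perfect, so it is a large atom.

Put $\sigma=\sigma_A(H_1)$ and $\Delta=\Gamma_A\setminus\sigma$. The simple group $\mathrm{Alt}(\Delta)$ is normal in $\bar H$, of index at most $2|\sigma|!<m!/2$. So $\varphi$ maps it isomorphically onto $\mathrm{Alt}(m)$. Since $m>6$, we can identify the cells equivariantly with $\Delta$. In particular $M=m+|\sigma|\le2Q_1$.

Let $a\in\Delta$ be the cell of $i$. By (6), $A_\Delta\le H_1$. In $A_\Delta$, the stabilizer of $i$ has index at most $s<m-1$ in the stabilizer of $a$, so it maps onto $\mathrm{Alt}(\Delta\setminus\{a\})$. Hence $\sigma_A(i)\subseteq\sigma\cup\{a\}$. Since $A_\Delta$ moves $i$, (6) forces $a\in\sigma_A(i)$.

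Thus $\Delta$ contains admissible sets $B$ of every size. For these, $A_Bi$ lies in the cells of $B$, so $|A_Bi|\le s|B|$ and $a$ is free. Finally, $a\notin\sigma\supseteq\sigma_A(H)$. ∎

**Lemma 10.** If $a\in\Gamma_A$ is free at $i$, $a'\in\Gamma_{A'}$ is light at $i$, and $|A'|\le|A|$, then $a=a'$.

*Proof.* Suppose that $a\ne a'$. We construct a cheap set. Choose disjoint sets $B$ and $B'$, admissible for $(i,a)$ and $(i,a')$ respectively, with $|B|=\lceil D^{0.8}\rceil$ and $|B'|=\lceil D^{0.9}\rceil$.

The group $E=A'_{B'}$ normalizes $A$ and fixes $B$ pointwise. This follows from (5) if $A'\ne A$, and from disjointness if $A'=A$. So $E$ normalizes $A_B$ and permutes its orbits.

The orbit $O=A_Bi$ satisfies $D^{0.8}\le|O|\le2D^{0.81}<|B'|$. Because $Ei$ maps equivariantly onto $B'$, the stabilizer of $O$ in $E$ is not transitive on $B'$. So $O$ has at least $|B'|$ distinct images under $E$. Hence there is $Y\subseteq Ei$, with $|Y|\le\lceil D^{0.2}\rceil$, such that $U=A_BY$ has size in $[D,2D]$.

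The subgroup fixing $i$ and all vertices of $B\cup B'$ has index at most $n^5(2Q_1)^{|B|+|B'|}=e^{O(D)}$. It normalizes $A_B$ and preserves $Ei$, a set of size at most $Q_2|B'|$. Fixing $Y$ as well multiplies the index by at most $(Q_2|B'|)^{|Y|}\le e^D$. The resulting subgroup preserves $U$, so $U$ is cheap, a contradiction. ∎

By Proposition 6 and Lemma 9, some point has a free vertex. By transitivity and Lemma 10, **every point $i$ has exactly one free vertex $a(i)$**. The map $i\mapsto a(i)$ is equivariant. Its image is therefore the union of the sets $\Gamma_A$ over one conjugacy class of atoms. From now on, $A$ belongs to this class, $\beta$ is the size of the class, and $M=|\Gamma_A|\in[K^{1/3}D,\,2Q_1]$.

Call $R_a=\{i:a(i)=a\}$ a *row*, and $\bigcup_{a\in\Gamma_A}R_a$ a *box*. All rows have the same size $N$, and $G_a$ is transitive on $R_a$.

If $[G:H]=e^{O(D)}$ and $j$ lies in an $H$-orbit of size at most $Q_2$, then

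$$\sigma_A(j)\subseteq\sigma_A(H)\cup\{a(j)\}.\tag{7}$$

Indeed, a vertex of $\sigma_A(j)\setminus\sigma_A(H)$ has admissible sets of every size that avoid $\sigma_A(H)$. By (6) it is light at $j$, so Lemma 10 applies.

## 6. The rows cannot be long

**Proposition 11.** $N\le D$.

*Proof.* Suppose that $N>D$. Let $k$ be a power of two, and let $S$ be a good pattern with $k\le|S|<2k$ and associated subgroup $H$. Put $x=D/k\in[2,D]$ and $\lambda=C_2Dx^{-1/3}$, where $C_2$ is a large constant. Note that $\lambda\ge C_2\max\{\sqrt{kD},D^{2/3}\}$.

Fewer than $k/4$ points of $S$ lie in rows $R$ with $\pi(S\cap R)>4x|S\cap R|$. So at least $k/4$ points of $S$ lie outside these rows and in $H$-orbits with size in $[D,Q_1]$. Call these points *marked*.

Let $i$ be marked, and put $a=a(i)\in\Gamma_A$, $Y=S\cap R_a$ and $h=|Y|$. We claim:

- **(i)** $\Pi(Y)\le(4x)^h$;
- **(ii)** $\big|\bigcup_{j\in S}\sigma_A(j)\big|\le\lambda$, and the points $j\in S$ with $a\in\sigma_A(j)$ are exactly those of $Y$;
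- **(iii)** $M\ge\lambda(Kx)^{16h}$.

Claim (i) is the AM–GM inequality. Claim (ii) follows from (7), because $a\notin\sigma_A(H)$ by Lemma 9.

*Proof of (iii).* Put $h'=\min\{h,\lceil\log Q_1\rceil\}$ and take $Y_0\subseteq Y$ of size $h'$. Then

$$\eta(Y_0)\le\log[G:H]+h'\log Q_2\le\lambda/200.$$

Since $N\ge200h'$, a random $G_a$-image of $Y_0$ has on average at least $h'/2$ points outside any given set of size at most $100h'$. So 200 such images cover a set $Y'\subseteq R_a$ of size exactly $100h'$, and $\eta(Y')\le\lambda$.

Put $y=\lceil\lambda/(100h')\rceil$, so that $5\le y\le\lambda/(50h')$. Choose a $y$-set $B\ni a$ whose other vertices avoid $\sigma_A(G_{(Y')})$. It is admissible for $(j,a)$ for every $j\in Y'$. The set $A_BY'$ therefore splits into $y$ equal pieces, one in each row $R_b$ with $b\in B$. Their common size lies between $100h'$ and $100h'\log Q_1\le\lambda$. So some union $U$ of pieces has size in $[\lambda,2\lambda]$.

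An element of $G_{(Y')}$ that preserves $B$ and the chosen subset of $B$ also preserves $U$. Hence (H) gives

$$\lambda\log\frac{KD}{2\lambda}\le\ell(U)\le\lambda+y\log\frac{2eM}{y}.$$

Since $50h'\le\lambda/y\le100h'$, we obtain

$$\frac M\lambda\ge\frac1{200eh'}\Big(\frac{Kx^{1/3}}{2eC_2}\Big)^{50h'}\ge(Kx)^{16h'}.$$

As $M\le2Q_1$, this forces $h'<\log Q_1$. So $h'=h$, which proves (iii).

*Bounding the weight.* Fix $k$, $h$ and $i$. Let $\mathcal F$ be the family of good $S$ with $k\le|S|<2k$ in which $i$ is marked and $|S\cap R_a|=h$. Suppose that $\mathcal F$ is nonempty. By (iii), $m=\lceil(Kx)^{15h}\rceil$ is at most $M/(4\lambda)$.

Choose a uniformly random $m$-set $B$ that is admissible for $(i,a)$, and put

$$J=\{j:\sigma_A(j)\cap B\ne\emptyset\}.$$

By (ii), each $S\in\mathcal F$ has $S\cap J=S\cap R_a$ with probability at least $1/2$. Hence

$$w(\mathcal F)\le2\,\mathbb E_B\mathbb E_z\sum_Y\widehat{f_z}(Y)^2,$$

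where $Y$ runs over the patterns in $R_a$ that contain $i$, have size $h$ and satisfy (i).

By (6), $A_B$ fixes every point outside $J$, so $f_z$ is $A_B$-invariant. This group permutes the $m$ disjoint rows indexed by $B$ transitively. So the inner sum is at most $1/m$. By (4) it is also at most $(Cx)^hI_i(f_z)^{3/2}$. Taking a weighted geometric mean, it is at most

$$m^{-1/3}(Cx)^hI_i(f_z)\le(Kx)^{-4h}I_i(f_z).$$

Thus $w(\mathcal F)\le2(Kx)^{-4h}I_i(f)$.

Sum over $i$ and $h$. Each $S$ has at least $k/4$ marked points, and $I(f)\le DV$. So the good patterns with size in $[k,2k)$ have weight at most $16K^{-4}x^{-3}V$. Summing over powers of two $k\le D/2$ contradicts Proposition 6. ∎

## 7. Short rows

We now know that $N\le D$. In fact $N\le\log M$. Otherwise the union of $y=\lceil D/N\rceil$ rows in one box would have $\ell\le\log\beta+y\log M\le3D$, and would be cheap. Put

$$\nu=\max\{N,2\}\le\log M.$$

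For any point $j$, the group $A\cap G_{a(j)}$ induces $\mathrm{Alt}(\Gamma_A\setminus\{a(j)\})$; use (5) if $a(j)\notin\Gamma_A$. Its subgroup $A\cap G_j$ has index at most $N<M-1$, so it has the same image. Thus $\sigma_A(j)\subseteq\{a(j)\}$. By (6), **$A_B$ fixes every point outside the rows indexed by $B$.**

**Lemma 12.** There is a constant $C_3\ge100$ with the following property. Let $g$ be a nonconstant Boolean function on a union of boxes, invariant under the groups $A_B$ of these boxes. Suppose that $10qI(g)/\operatorname{Var}g\le D'\le M/100$, and define $k_0$ by

$$k_0^{1-1/\nu}M^{1/\nu}=C_3D'.$$

Then the sum of $\hat g(S)^2$ over nonempty $S$ with $\pi(S)\le D'$ and $|S|\le k_0$ is at least $\frac12\operatorname{Var}g$. In particular $k_0\ge1$.

*Proof.* Let $k\le D'$ be a power of two and put $x=D'/k$. Let $w_k$ be the sum of $\hat g(S)^2$ over patterns with $\pi(S)\le D'$ and $k\le|S|<2k$. Each such $S$ meets at least $k/(2N)$ rows in a nonempty pattern $Y$ with $\pi(Y)\le2x|Y|$.

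Fix such a pattern $Y$ in a row $R_a$. Put $m=\lfloor M/(4k)\rfloor$. Choose a random $m$-set $B\ni a$ of vertices in the same box, and let $J$ be the union of their rows. If $|S|<2k$ and $S\cap R_a=Y$, then $S\cap J=Y$ with probability at least $1/2$. Also $g_z$ is $A_B$-invariant, so $\widehat{g_z}(Y)^2\le1/m$. Therefore

$$\sum_{|S|<2k,\ S\cap R_a=Y}\hat g(S)^2\le2m^{-1/2}\,\mathbb E_{B,z}|\widehat{g_z}(Y)|.$$

Let $i\in Y$ maximize $r_i=r_i(Y)$. By (2),

$$|\widehat{g_z}(Y)|\le I_i(g_z)\,r_i^{-1/2}\prod_{j\in Y\setminus\{i\}}r_j^{1/2}\le I_i(g_z)\,(2x)^{(\nu-2)/2}.$$

The last step is clear if $|Y|=1$. Otherwise $r_i^{-1/2}$ cancels the largest factor of the product, and the remaining $|Y|-2$ values $r_j$ have average at most $2x$.

Each point lies in at most $q^N$ patterns $Y$. Summing over $Y$ and using $I(g)\le D'\operatorname{Var}g$, we get

$$\frac{w_k}{\operatorname{Var}g}\le C^\nu x^{\nu/2}\Big(\frac kM\Big)^{1/2}=\Big[\frac{C^2}{C_3}\Big(\frac{k_0}k\Big)^{1-1/\nu}\Big]^{\nu/2}.$$

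For $C_3$ large, the sum over powers of two $k>k_0/2$ is at most $1/10$. Together with (3), this proves the lemma. ∎

From now on, let $k_0\ge1$ correspond to $g=f$ and $D'=D$. Put $\rho=(k_0/M)^{1/\nu}$. Since $C_3D\le M$, we have $\rho\le1$. Also $\rho D=k_0/C_3\le k_0$. Let $\mathcal L$ be the family of tame patterns of size at most $k_0$. It has weight at least $V/2$.

**Lemma 13.** $\log\beta+\nu=O(k_0)$.

*Proof.* **The number of boxes.** Fix a box $J$. Let $\mathbb E_J$ average over its coordinates, and put

$$\theta=\|f-\mathbb E_Jf\|_2^2=\mathbb E_z\operatorname{Var}(f_z).$$

By transitivity, $\theta$ is the same for all boxes. Every nonconstant restriction $g=f_z$ satisfies

$$10qI(g)/\operatorname{Var}g\ge M^{1/\nu}/C_3.$$

This is trivial if the left side exceeds $M/100$, and otherwise it is the last assertion of Lemma 12. Averaging over $z$ and summing over boxes gives

$$\beta\theta\le C_3DM^{-1/\nu}V\le k_0V.$$

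Let $v$ be the sum of $\hat f(S)\chi_S$ over those $S\in\mathcal L$ that meet $J$. It is invariant under the group generated by the $\beta$ atoms, which induces $\mathrm{Alt}(M)^\beta$ on the rows. Let $\tau$ be a uniform element of this group.

Any set $U$ meets at least $|U|/\nu$ rows, so $\mathbb P(U\subseteq\tau S)\le\rho^{|U|}$ for $S\in\mathcal L$. Hence, for $S,S'\in\mathcal L$,

$$\mathbb E_\tau\prod_{i\in\tau S\cap S'}r_i(S')\le\prod_{i\in S'}\big(1+\rho\, r_i(S')\big)\le e^{\rho D}\le e^{k_0}.$$

Lemma 3 now gives $\|v\|_4\le C^{k_0}\|v\|_2$. Since $f$ is Boolean,

$$\|f-\mathbb E_Jf\|_{4/3}^{4/3}\le\|f-\mathbb E_Jf\|_1=2\theta.$$

Applying Hölder's inequality to $\|v\|_2^2=\langle v,f-\mathbb E_Jf\rangle$ gives $\|v\|_2^2\le C^{k_0}\theta^{3/2}$. Summing over boxes,

$$V/2\le C^{k_0}\beta\,\theta^{3/2}\le C^{k_0}\beta^{-1/2}(k_0V)^{3/2}.$$

So $\log\beta=O(k_0)$.

**The row length.** Since $r\le\rho^{-1}e^{\rho r}$, every $S\in\mathcal L$ has $\Pi(S)\le M^{k_0/\nu}e^{k_0}$. Also $I_i(f)=I(f)/n\le D/M$. So (4) gives

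$$V/2\le C^{k_0}M^{k_0/(2\nu)}D^{3/2}M^{-1/2}V.$$

Take logarithms, and use $D\le k_0M^{1/\nu}$, $k_0\ge1$ and $\nu\le\log M$. We get $\frac12\log M=O(k_0\log M/\nu)$, that is, $\nu=O(k_0)$. ∎

**End of the proof of Theorem 1(a).** Suppose first that $N\ge2$, so that $\nu=N$. Let $U$ be a union of $y=\lceil k_0/N\rceil$ rows in one box. By Lemma 13, $k_0\le|U|=O(k_0)$, and

$$|U|\,|U^G|^{1/|U|}\le|U|\,\beta^{1/k_0}\Big(\frac{eM}{y}\Big)^{1/N}=O\big(k_0^{1-1/N}M^{1/N}\big)=O(D).$$

This contradicts (H).

Therefore $N=1$. Then $A_{\Gamma_A}$ induces the alternating group on one box and fixes all other points, so $G$ contains a 3-cycle. Take $U$ to be a box. It has $|U|=M$ and $|U^G|=\beta\le e^D\le e^M$. By Lemma 13 with $\nu=2$,

$$T(G)\le e\sqrt{M\log(e\beta)}=O\big(\sqrt{Mk_0}\big)=O(D).$$

These are the two conclusions promised in §3. ∎

## References

1. L. Babai, *Graph isomorphism in quasipolynomial time*, STOC 2016; full version arXiv:1512.03547.
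2. J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial, *The influence of variables in product spaces*, Israel J. Math. 77 (1992), 55–64.
3. J. Bourgain and G. Kalai, *Influences of variables and threshold intervals under group symmetries*, Geom. Funct. Anal. 7 (1997), 438–461.
4. J. D. Dixon and B. Mortimer, *Permutation Groups*, Springer, 1996.
5. E. Friedgut and G. Kalai, *Every monotone graph property has a sharp threshold*, Proc. Amer. Math. Soc. 124 (1996), 2993–3002.
6. G. Kalai and E. Mossel, *Sharp thresholds for monotone non Boolean functions and social choice theory*, arXiv:1011.3566.
7. D. M. Kane, *The average sensitivity of an intersection of half spaces*, STOC 2014.
8. P. Keevash, N. Lifshitz, E. Long and D. Minzer, *Hypercontractivity for global functions and sharp thresholds*, J. Amer. Math. Soc. 37 (2024).
9. E. Kelman, G. Kindler, N. Lifshitz, D. Minzer and M. Safra, *Towards a proof of the Fourier–entropy conjecture?*, Geom. Funct. Anal. 30 (2020), 1097–1138.
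10. P. Kleidman and M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge University Press, 1990.
11. S. Lepsveridze and A. Lin, *Optimal thresholds for monotone non-Boolean functions*, arXiv:2509.07246.
12. A. Maróti, *On the orders of primitive groups*, J. Algebra 258 (2002), 631–640.
13. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
14. OpenAI, *A sharp threshold bound for monotone graph properties*, preprint, September 2026, github.com/openai/math.
15. OpenAI, *A uniform influence bound for hypergraph properties*, preprint, October 2026, github.com/openai/math.
16. H. Wielandt, *Eine Verallgemeinerung der invarianten Untergruppen*, Math. Z. 45 (1939), 209–244.
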